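\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\ex}{\mathbf e}
\newcommand{\hh}{\mathfrak h}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Isoperimetric partitions of curved surfaces]{Isoperimetric partitions of curved surfaces:\\ the second-order term in the honeycomb theorem\\ and the proliferation of defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

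\begin{document}

\begin{abstract}
Let $\psi(N)$ be the least perimeter needed to divide a closed Riemannian surface, rescaled to have area $N$, into $N$ chambers of unit area. Hales' honeycomb theorem identifies the leading term $12^{1/4}N$. We prove that on every non-flat surface $\psi(N)-12^{1/4}N$ lies between two positive multiples of $\sqrt N$ when $N$ is large. We also prove that every minimizer has at least $c\sqrt N$ cells which are not unit-area hexagons, and that these defects become dense in the curved part of the surface. The chambers are not assumed to be connected. In particular, for large $N$ the minimizers on the round sphere do not consist of twelve pentagons and $N-12$ hexagons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper is about the shortest way of dividing a closed surface into a large number $N$ of chambers of equal area.

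Almgren asked for a classification of perimeter-minimizing clusters \cite[VI.1(6)]{Alm}. For a fixed number of planar chambers, Cicalese, Leonardi and Maggi \cite{CLM} gave a first general answer. Their improved convergence theorem implies that only finitely many diffeomorphism types occur near any given vector of areas. As $N\to\infty$ one cannot expect a list of minimizers. The natural questions are then how the least perimeter grows and how far minimizers are from the hexagonal honeycomb.

On a curved surface there are two competing answers to the second question. Topology requires only a bounded number of non-hexagonal cells, such as twelve pentagons on the sphere. Elasticity theory predicts instead that a curved crystal lowers its energy by creating a number of defects proportional to $\sqrt N$. We prove that isoperimetric partitions have at least this many defects, and we determine the exact order of the second term in the expansion of the least perimeter.

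The proof has two independent parts. The first is a construction of area-preserving maps with dislocations (Theorem \ref{thm maps}), which gives an excess of perimeter of order $\sqrt N$ with no logarithmic loss. The second is an inequality (Theorem \ref{thm product}) stating that, in the presence of curvature, the excess of perimeter times the amount of defects is at least of order $N$.

In section \ref{sec history} we review earlier work, in section \ref{sec main} we state the main theorems, and in section \ref{sec intro appl} we give some consequences for the sphere.

\subsection{Honeycombs and curved crystals}\label{sec history}
Three lines of research are relevant here.

\medskip
\noindent{\it (A) Few chambers}: The minimizing partitions of $\mathbb S^2$ into $3$, $4$ and $12$ equal areas were found in \cite{Mas,Eng,Hal2}. Following the work of Milman and Neeman \cite{MN}, the problem with at most $n+2$ chambers in $\mathbb S^n$ and $\R^n$ has recently been solved \cite{Wan,LWXZ}. These results do not address large $N$.

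\medskip
\noindent{\it (B) Many chambers in flat geometry}: Hales \cite{Hal} proved that the honeycomb is optimal in the plane and on the flat tori that it tiles. A sharp stability estimate on such tori is proved in \cite{CM}. For $N$ unit areas in the plane, Heppes and Morgan \cite{HM} showed that the least perimeter exceeds $12^{1/4}N$ by a quantity of order $\sqrt N$. There the excess is forced by the outer boundary of the cluster, which is absent on a closed surface. The work closest to ours is by Caroccia, DeMason and Maggi \cite{CDM}. They prove a quantitative form of Hales' inequality and deduce that low-energy planar clusters without very small cells have $O(\sqrt N)$ non-hexagonal chambers.

\medskip
\noindent{\it (C) Curved crystals}: In the computations of Cox and Flikkema \cite{CF}, the best partitions of the sphere found for $N\ge14$ consist of twelve pentagons and $N-12$ hexagons. For large spherical crystals, Bowick, Nelson and Travesset \cite{BNT} predicted additional chains of defects, or {\it scars}, which were then observed in colloids \cite{Bau}. Rigorous results on walls of dislocations, such as \cite{LL,FGS}, concern continuum energies on flat domains.

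\medskip
To our knowledge, the order of the second term in the least perimeter was not known on any curved surface. Nor was it known that the number of defects of minimizers is unbounded.

\subsection{The main theorems}\label{sec main}
Let $M$ be a closed, connected, smooth Riemannian surface of unit area, and let $K$ be its Gauss curvature. We denote by $M_N$ the same surface rescaled to have area $N$, so that its curvature is $K/N$. An {\it $N$-partition} $\E=\{\E(h)\}_{h=1}^N$ is a partition of $M_N$ into sets of finite perimeter and unit area, called {\it chambers}. We set
\[
P(\E)=\frac12\sum_{h=1}^NP(\E(h))\,,\qquad \psi(N)=\inf_\E P(\E)\,,\qquad c_0=12^{1/4}\,,
\]
and
\[
\ex(\E)=1+\big(P(\E)-c_0N\big)_+\,.
\]
Here $2c_0$ is the perimeter of the regular hexagon of unit area. A minimizer is called an {\it isoperimetric partition}. Minimizers exist, and their boundaries consist of finitely many smooth curves meeting in threes \cite{Alm,Mor}.

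\begin{definition}
An $N$-partition is {\it regular} if its boundary $\pa\E$ is a network in the sense of section \ref{sec networks}. Isoperimetric partitions are regular. The connected components of the chambers are called {\it cells}. A chamber is {\it hexagonal} if it is homeomorphic to a disk and has six vertices. A cell which is not a hexagonal chamber is {\it defective}. The {\it defect set} $D(\E)$ is the union of the closures of the defective cells.
\end{definition}

\begin{definition}
For $E\subset M_N$ we set $\alpha(E)=\inf|E\,\Delta\,\exp_x(H')|$. The infimum is over all $x\in M_N$ and all regular hexagons $H'\subset T_xM_N$ of unit area centered at the origin.
\end{definition}

We write $B_{x,r}$ for geodesic disks in $M_N$, and $I_r(S)$ for the $r$-neighborhood of a set $S$.

\begin{theorem}[The second-order term]\label{thm energy}
If $M$ is not flat, then there exist positive constants $c$, $C$ and $N_0$ such that
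\[
12^{1/4}N+c\sqrt N\le\psi(N)\le12^{1/4}N+C\sqrt N\,,\qquad\forall N\ge N_0\,.
\]
The upper bound holds on every closed surface.
\end{theorem}

\begin{theorem}[Proliferation of defects]\label{thm defects}
Let $0<\kappa\le\max|K|$. There exist positive constants $c$, $C$, $\rho$ and $N_0$, depending on $M$ and $\kappa$, such that every isoperimetric $N$-partition $\E$ with $N\ge N_0$ has the following properties.
\begin{enumerate}
\item[(i)] $\E$ has at least $c\sqrt N$ defective cells.
\item[(ii)] If $|K(x)|\ge\kappa$ and $r\le\rho\sqrt N$, then
\[
1+|I_1(D(\E))\cap B_{x,r}|\ge c\,r^6\,N^{-5/2}\,.
\]
\item[(iii)] One has $\sum_{h=1}^N\alpha(\E(h))^2\le C\sqrt N$. If the chambers of $\E$ are connected, then at most $C\sqrt N$ of them are not hexagonal.
\end{enumerate}
\end{theorem}

Statements (i) and (ii) come from an inequality which does not require minimality.

\begin{theorem}[Defects times excess]\label{thm product}
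Let $\kappa>0$ and $\ell\ge10$. There exist positive constants $c$, $\rho$ and $N_0$, depending on $M$, $\kappa$ and $\ell$, with the following property. Let $N\ge N_0$, and let $\E$ be a regular $N$-partition whose hexagonal chambers have perimeter at most $\ell$. If $|K(x)|\ge\kappa$ and $r\le\rho\sqrt N$, then
\begin{equation}\label{product}
\big(1+|I_1(D(\E))\cap B_{x,r}|\big)\;\ex(\E)\ge c\,\frac{r^6}{N^2}\,.
\end{equation}
\end{theorem}

\begin{remark}
Curvature is necessary for the lower bounds. On a flat torus tiled by $N$ regular hexagons one has $\psi(N)=c_0N$, and the minimizer has no defects \cite{Hal}.
\end{remark}

\begin{remark}
Three questions are left open. We do not prove that chambers are connected, so the upper bound on the {\it number} of non-hexagonal chambers in (iii) is conditional. All the other statements are unconditional. We do not prove that $(\psi(N)-c_0N)/\sqrt N$ converges. Finally, we do not prove that the defects of minimizers are arranged along curves.
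\end{remark}

\begin{remark}
Here is an outline of the proofs. For the upper bound we use walls of dislocations, as in Read and Shockley \cite{RS}. Set $R=\sqrt N$. Two neighboring grains of size $tR$ can be misoriented by as little as $t^2$, so the walls between all such grains cost about $R\log(1/t)$. A single generation of grains needs $t$ to be a negative power of $R$, and so loses a logarithm. We use instead all the dyadic generations at once, in the spirit of the branching constructions of \cite{KM}. Generation $j$ then costs $O((1+j)2^{-j}R)$, which is summable.

For the lower bounds we first erase very small cells, as in \cite{Hal}, and apply the inequality of \cite{CDM}. Away from defects, geometric rigidity \cite{FJM} provides lattice coordinates $y$ which are almost isometric at any chosen scale $L$. The function $(\pa y)^6$ is single-valued and almost holomorphic, and its modulus is prescribed by the metric. Curvature makes these two properties incompatible. Defects contribute an error proportional to $L$, and elastic strain an error proportional to $1/L$. Optimizing in $L$ gives \eqref{product}. The principle that only dislocations can make the lattice orientation vary also underlies \cite{MSZ,LL}.
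\end{remark}

\subsection{Some applications of the main theorems}\label{sec intro appl}
On the round sphere, the pattern found in \cite{CF} cannot persist for large $N$. With cells of bounded perimeter, it does not even give the correct leading term.

\begin{corollary}\label{cor fullerene}
Let $M$ be the round sphere and let $N$ be large. No isoperimetric $N$-partition consists of twelve pentagons and $N-12$ hexagons. Moreover, given $\ell$ there is $c>0$ such that, for $N$ large, every regular $N$-partition with chambers of perimeter at most $\ell$ and with $k\le\sqrt N$ defective cells satisfies
\[
P(\E)\ge12^{1/4}N+\frac{c\,N}{k+1}\,.
\]
\end{corollary}

The defects also cannot be confined to twelve scars, or to any fixed finite family of curves.

\begin{corollary}\label{cor dense}
If $K$ never vanishes, then for $N$ large every point of $M_N$ lies within distance $C\,N^{5/12}$ of the defect set of any isoperimetric $N$-partition. Seen on $M$, the defect sets therefore converge to the whole surface in Hausdorff distance.
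\end{corollary}

\subsection{Organization of the paper}
Section \ref{sec prel} collects notation and the results we quote. Section \ref{sec maps} contains the construction and the upper bound. In section \ref{sec reduction} we study regular partitions of arbitrary excess. In section \ref{sec curvature} we prove the main theorems, and in section \ref{sec appl} the two corollaries. Appendix \ref{sec appendix} contains the proof of a lemma on maps with prescribed Jacobian.

\section{Notation and preliminaries}\label{sec prel}

\subsection{Networks and partitions}\label{sec networks}
Throughout, $N$ is large and $R=\sqrt N$. The positive constants $c$ and $C$ may change from line to line. They depend only on $M$ and on the parameters in the statement being proved.

Euclidean disks are denoted by $\D_{z,r}$, and $\D_r=\D_{0,r}$. We fix a regular hexagon $H\subset\R^2$ of unit area centered at the origin. We let $\Lambda$ be the lattice such that $\{\xi+H\}_{\xi\in\Lambda}$ is the honeycomb, and we set $\T=\R^2/\Lambda$. In normal coordinates $z$ on $M_N$, the metric is $\Id+O(|z|^2/N)$ and the Christoffel symbols are $O(|z|/N)$.

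A {\it network} $\Gamma\subset M_N$ is a finite union of embedded piecewise smooth curves, called {\it edges}, with the following properties. Each edge is either closed or has two distinct endpoints, called {\it vertices}. Edges meet only at vertices, exactly three at each. The two sides of an edge lie in different {\it faces}, that is, in different components of $M_N\setminus\Gamma$.

The closure of a face $F$ is then a compact surface with boundary. We denote by $k_F$ its number of vertices, by $b_F$ its number of boundary curves, and by $\chi(F)\le2-b_F$ its Euler characteristic. A boundary curve which is not a closed edge has at least two vertices. Euler's formula reads
\begin{equation}\label{euler}
\sum_F\big(k_F-6\chi(F)\big)=-6\chi(M)\,.
\end{equation}

\begin{lemma}\label{lemma cut}
A set of finite perimeter $U\subset M_N$ of integer area $j$ can be divided into $j$ sets of unit area by cuts of total length at most $Cj$. Consequently, in an isoperimetric partition the interface between any two chambers has length at most $C$.
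\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $1$-separated set. By the coarea formula there are $r_i\in(1,2)$ such that $\HH^1(U^{(1)}\cap\pa B_{x_i,r_i})\le|U\cap B_{x_i,2}|$, where $U^{(1)}$ is the set of density points of $U$. By bounded overlap, these cuts have total length at most $Cj$. Now sweep the sets $U\cap B_{x_i,r_i}\setminus\bigcup_{k<i}B_{x_k,r_k}$, one after the other, by circles centered at $x_i$. Make a further cut whenever the total area swept is an integer. Each of these $j-1$ cuts has length at most $C$.

For the last assertion, apply the first one to the union of two chambers and use minimality.
\end{proof}

\subsection{Hexagonal isoperimetric inequalities}
Let $\gamma$ be a closed Lipschitz curve in $\R^2$ with $k\ge2$ marked points. Let $L$ be its length and $A$ its oriented area. Let $\ell_i$ be the length of the $i$-th arc, and let $x_i$ be the oriented area between this arc and its chord, positive for an outward bulge. Dido's inequality gives $|x_i|\le\ell_i^2/2\pi$. We set
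\[
\tau(x)=\max\{-1/2,\min\{1/2,x\}\}\,,\qquad\sigma=\sum_i\tau(x_i)\,.
\]
Jordan curves are oriented counterclockwise. For such a curve, $d_{\rm hex}$ denotes the least area of the symmetric difference between the enclosed region and a regular hexagon of area $A$.

\begin{theorem}\label{thm quoted}
\begin{enumerate}
\item[(a)] {\rm(Hales \cite{Hal}, in the form of \cite[Theorem A]{CDM}.)} If $k=6$ and $A=1$, then $L+c_0\sigma\ge2c_0$. Equality holds only for a regular hexagon marked at its vertices.
\item[(b)] {\rm(Caroccia--DeMason--Maggi \cite{CDM}.)} There are $a_1,a_2,a_3>0$ such that, if $\gamma$ is a Jordan curve with $1/100\le A\le1$, then
\[
L+a_1(k-6)+c_0\sigma\ge2c_0A+a_2|k-6|+a_3\,1_{\{k=6\}}\big(d_{\rm hex}^2+1-A\big)\,.
\]
\item[(c)] {\rm(Indrei--Nurbekyan \cite{IN}.)} For a convex hexagon $\Pi$, the deficit $P(\Pi)^2-4c_0^2|\Pi|$ controls, up to a constant, the variance of the side lengths and the variance of the distances of the vertices from their barycenter.
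\end{enumerate}
\end{theorem}

Testing (b) on a circle of area $1/100$ with two marked points gives $a_1<1/10$. We shall need areas larger than one, and some control on the vertices. To this end we set
\[
\Theta(A)=2c_0\min\{1,A\}-\tfrac12(A-1)_+\,,\qquad\hh(\gamma)=L+a_1(k-6)+c_0\sigma-\Theta(A)\,.
\]
When $k=6$, we let $\eta(\gamma)$ be the least maximal distance between the marked points and the corresponding vertices of a regular hexagon of unit area, both listed counterclockwise.

\begin{lemma}\label{lemma planar}
Let $\gamma$ be a Jordan curve with $L\le11$ and $A\ge1/100$. Then $\hh(\gamma)\ge a_2|k-6|$. If $k=6$, then
\[
\hh(\gamma)\ge c\,\big(|A-1|+d_{\rm hex}^2+\eta(\gamma)^2\big)\,.
\]
\end{lemma}

\begin{proof}
{\it Step one}: We prove everything except the bound on $\eta$. By Theorem \ref{thm quoted}(b) we may assume that $A>1$. Note that $A<10$. For $s>0$, Dido's inequality gives
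\[
\frac{d}{ds}\big(s\ell_i+c_0\tau(s^2x_i)\big)\ge\ell_i-\sqrt2\,c_0\sqrt{|x_i|}\ge\Big(1-\frac{c_0}{\sqrt\pi}\Big)\ell_i\ge-0.051\,\ell_i\,.
\]
Integrate from $\lambda=A^{-1/2}$ to $1$, and use $1-\lambda\le(A-1)/2$ and $L\le11$. This gives $\hh(\gamma)\ge\hh(\lambda\gamma)+(A-1)/5$. It remains to apply (b) to $\lambda\gamma$.

\medskip
\noindent{\it Step two}: Let $k=6$. Since $\eta\le C$, it suffices to prove $\eta^2\le C\hh$ along a sequence of curves with $\hh\to0$. By step one, $A\to1$. Parametrize each of the six arcs with constant speed on a fixed interval. Up to translations and subsequences, the curves converge uniformly. Oriented areas pass to the limit and length is lower semicontinuous. By Theorem \ref{thm quoted}(a), the limit is a regular hexagon marked at its vertices.

Hence $x_i\to0$, and the marked points span a convex hexagon $\Pi$ whose sides tend to $c_0/3$. Its area is $1+t$, where $t=A-1-X$ and $X=\sum_ix_i$. The shortest arc that encloses area $x$ with a chord of length $s$ has length $s+6x^2/s^3+O(x^4)$. As $6(3/c_0)^3>25$, eventually
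\[
L\ge P(\Pi)+20\sum_ix_i^2\,.
\]
The lengths appearing in Theorem \ref{thm quoted}(c) determine the six triangles of $\Pi$ at the barycenter, whose central angles add up to $2\pi$. Therefore (c) gives $P(\Pi)\ge2c_0\sqrt{1+t}+c\,\bar\eta^2$, where $\bar\eta$ is the vertex distance from $\Pi$ to a regular hexagon of the same area. For small $t$,
\[
2c_0\sqrt{1+t}\ge2c_0+c_0t-\frac{t^2}2\ge2c_0+c_0(A-1)-c_0X-(A-1)^2-6\sum_ix_i^2\,.
\]
Since $\sigma=X$ and $2c_0+c_0(A-1)-\Theta(A)\ge c_0|A-1|$, we obtain
\[
\hh\ge|A-1|+14\sum_ix_i^2+c\,\bar\eta^2\,.
\]
We conclude because $\eta\le\bar\eta+C|t|$.
\end{proof}

\subsection{Geometric rigidity and prescribed Jacobians}

\begin{theorem}[Friesecke--James--M\"uller \cite{FJM}]\label{thm FJM}
For every disk $\D\subset\R^2$ and every $u\in W^{1,2}(\D;\R^2)$ there is $O\in SO(2)$ such that
\[
\int_\D|Du-O|^2\le C\int_\D\dist(Du,SO(2))^2\,,
\]
where $C$ is an absolute constant.
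\end{theorem}

For functions on $\R^2$ we use the norm
\[
\|f\|_*=\|f\|_{C^{0,1/2}(\R^2)}+\sup_{z\in\R^2,\ t\ge1}t^{-1/2}\|f\|_{L^2(\D_{z,t})}\,.
\]
The next lemma is a variant of the perturbative step in \cite{DM}. It is proved in Appendix \ref{sec appendix}.

\begin{lemma}\label{lemma jacobian}
There are absolute constants $\delta_0$ and $C$ such that, if $f\in L^2(\R^2)$ and $\|f\|_*\le\delta_0$, then there is $v\in C^1(\R^2;\R^2)$ with
\[
\det(\Id+Dv)=1+f\,,\qquad\|Dv\|_*\le C\|f\|_*\,.
\]
\end{lemma}

\section{Area-preserving maps with dislocations}\label{sec maps}

\subsection{Construction of the maps}

\begin{theorem}\label{thm maps}
Every $x_0\in M$ has an open neighborhood $V$ with the following property. For $N$ large there exist a set $Z\subset M_N$, which is the union of at most $CR$ closed disks of radius $C$, and a $C^1$-map $y:V\setminus Z\to\T$ whose differential has singular values $\mathrm s$ and $1/\mathrm s$, where
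\begin{equation}\label{strain}
1\le\mathrm s\le2\,,\qquad\int_{V\setminus Z}(\mathrm s-1)^2\le C\,R\,.
\end{equation}
Here $V$ carries the metric of $M_N$.
\end{theorem}

\begin{proof}
We use a large parameter $\lambda$ and a small parameter $\rho$. They are chosen in this order, and then $N$ is taken large. Until the last paragraph of the proof, the constants do not depend on $\lambda$ or $\rho$.

\medskip
\noindent{\it Step one}: We introduce the charts to be glued. Choose coordinates on $M$ centered at $x_0$ in which the metric has determinant one and equals $\Id$ at the origin. Dilate them by $R$. The metric $g$ of $M_N$ then satisfies $\det g=1$ and $|Dg|\le C/R$. We set
\[
SO(x)=SO(2)\sqrt{g(x)}\,,\qquad Q_0=[-\rho R,\rho R]^2\,.
\]
For a square $Q\subset Q_0$ of side $r$, let $Y_Q$ be a positively oriented system of normal coordinates centered at the center of $Q$. On the concentric square $2Q$,
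\begin{equation}\label{chart1}
\dist(DY_Q(x),SO(x))\le C(r/R)^2\,,\qquad|D^2Y_Q|\le C/R\,.
\end{equation}
If $Q'\subset Q$ is another square, then $Y_{Q'}\circ Y_Q^{-1}$ has second derivatives of size $O(r/R^2)$, by the bound on the Christoffel symbols. After rotating $Y_{Q'}$ we thus have
\begin{equation}\label{chart2}
|DY_{Q'}-DY_Q|\le C(r/R)^2\qquad\mbox{on $2Q$}\,.
\end{equation}

\medskip
\noindent{\it Step two}: We define a map $y_0$ with values in $\T$ on $Q_0$ minus a finite set. The square $Q_0$ has generation $0$ and side $r_0=2\rho R$. Suppose that the squares of generation $j$ have side $r_j$. If $r_j^3<32R^2$, we stop, call these squares {\it terminal}, and set $y_0=Y_Q$ mod $\Lambda$ on each of them. Otherwise we let
\[
n_j=\Big\lceil\frac{r_j^3}{2R^2}\Big\rceil\ge16\,,\qquad\ell_j=\frac{r_j}{2n_j}\,,\qquad\mbox{so that}\qquad\frac{R^2}{2r_j^2}\le\ell_j\le\frac{R^2}{r_j^2}\,.
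\]
Divide each square $Q$ of generation $j$ into four quarters, and each quarter into $n_j^2$ squares of side $\ell_j$. The small squares touching the boundary of the quarter are the {\it blocks} of generation $j$. The others form a square $Q'$ of generation $j+1$, for which we choose $Y_{Q'}$ as in \eqref{chart2}. Its side satisfies
\[
\tfrac7{16}\,r_j\le r_{j+1}\le\tfrac12\,r_j\,.
\]
In particular $2\le\ell_{j+1}/\ell_j\le C$, and the terminal squares have side comparable to $R^{2/3}$. Since $4^j\le(r_0/r_j)^2$, the total number of blocks is at most
\begin{equation}\label{number blocks}
C\sum_j\frac{r_0^2}{r_j^2}\,\frac{r_j^3}{R^2}\le C\,R\,.
\end{equation}
We take $\rho$ so small that $\ell_0\ge10\lambda$.

On the blocks surrounding $Q'$ we set $y_0=Y_Q+w$, where the $\T$-valued map $w$ is defined as follows.
\begin{enumerate}
\item[(1)] On the boundary of the quarter, $w=0$.
\item[(2)] On $\pa Q'$, $w=Y_{Q'}-Y_Q$ mod $\Lambda$.
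\item[(3)] Each remaining side of a block joins these two curves. Along it, $w$ follows a shortest path in $\T$ at constant speed.
\item[(4)] Inside a block $B$, $w$ is constant along the rays from the center $x_B$.
\end{enumerate}
By \eqref{chart2}, and since $\T$ has bounded diameter, $w$ is $(C/\ell_j)$-Lipschitz on $\pa B$. Hence $|Dw|\le C/|x-x_B|$ in $B$. The definitions agree on common boundaries, so $y_0$ is locally Lipschitz away from the centers of the blocks.

Set $\omega(x)=1/|x-x_B|$ in each block $B$, and $\omega=R^{-2/3}$ in the terminal squares. Let $x\in Q_0$ be at distance at least $2$ from $\pa Q_0$ and from the centers. The disk $\D_{x,1}$ meets blocks or terminal squares of at most two consecutive generations, and $\omega$ is comparable to $\omega(x)$ on it. By \eqref{chart1} and \eqref{chart2} there is $A_x\in SO(x)$ with
\begin{equation}\label{local strain}
|Dy_0-A_x|\le C\,\omega(x)\qquad\mbox{a.e. on $\D_{x,1}$}\,.
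\end{equation}

\medskip
\noindent{\it Step three}: Let $\omega_\lambda=\min\{\omega,1/\lambda\}\,1_{Q_0}$. We prove that
\begin{equation}\label{morrey}
\int_{\D_{z,t}}\omega_\lambda^2\le C\big(\sqrt\rho+\lambda^{-1}+R^{-1/3}\big)\,t\,,\qquad\forall z\in\R^2,\ t\ge1\,.
\end{equation}
We may assume $t\le r_0$, since $Q_0\subset\D_{r_0}$. The terminal squares contribute at most $Ct^2R^{-4/3}\le CtR^{-1/3}$.

Consider the generations with $\ell_j\le8t$. At most $C(t/\ell_j)(1+t/r_j)$ blocks of generation $j$ meet $\D_{z,t}$. Each contributes at most $C\log\ell_j\le C\ell_j^{1/4}$. Recall that $\ell_j$ is comparable to $(R/r_j)^2$, and that $1+t/r_j\le CR/r_j$. These generations therefore contribute at most
\[
C\,t\sum_j(r_j/R)^{1/2}\le C\sqrt\rho\;t\,.
\]

For each generation with $\ell_j>8t$, the disk meets at most $C$ blocks. Suppose that it comes within distance $\ell_j/4$ of the center of one of them. Then it is contained in that block, where $\omega_\lambda^2\le1/(\lambda|x-x_B|)$, and the whole integral is at most $2\pi t/\lambda$. Otherwise these generations contribute at most $C\sum_{\ell_j>8t}t^2/\ell_j^2\le Ct/\ell_0$. This proves \eqref{morrey}.

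\medskip
\noindent{\it Step four}: We correct the Jacobian. Let $y_1$ be obtained by convolving the local lifts of $y_0$ with a smooth probability density supported in $\D_1$. This is a well defined $\T$-valued map at the points considered in \eqref{local strain}, and there
\[
|Dy_1(x)-A_x|+|D^2y_1(x)|\le C\,\omega(x)\,.
\]
Let $\Omega$ be the set of points of $Q_0$ at distance more than $2\lambda$ from $\pa Q_0$ and from the centers. Choose a cut-off function $\zeta$ with $|\nabla\zeta|\le C$, equal to $1$ on $\Omega$, and vanishing within distance $\lambda$ of the centers and of $\R^2\setminus Q_0$. Since $\det A_x=1$, the function $f=\zeta\,(\det Dy_1-1)$ satisfies
\[
|f|+|\nabla f|\le C\omega_\lambda\,.
\]
By \eqref{morrey}, we can make $\|f\|_*$ as small as we wish.

Let $v$ be given by Lemma \ref{lemma jacobian}, normalized to have zero mean on $Q_0$, and set $\Psi(x)=x+v(x)$. Since $\|Dv\|_{C^0}$ is small, $\Psi$ is a bi-Lipschitz diffeomorphism of $\R^2$, and $|v|\le\rho R/4$ on $Q_0$. Hence $\frac34Q_0\subset\Psi(Q_0)\subset2Q_0$. By the definition of $\|\cdot\|_*$ and the Poincar\'e inequality,
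\begin{equation}\label{v bounds}
\int_{Q_0}|Dv|^2+\frac{|v|^2}{R^2}\le C\,R\,.
\end{equation}
The map $y=y_1\circ\Psi^{-1}$ satisfies $\det Dy=1$ on $\Psi(\Omega)$. Moreover, for $x\in\Omega$,
\[
\dist\big(Dy(\Psi(x)),SO(\Psi(x))\big)\le C\Big(\omega_\lambda(x)+|Dv(x)|+\frac{|v(x)|}R\Big)\,.
\]
The right-hand side is uniformly small, and the square of its $L^2$-norm is at most $CR$, by \eqref{morrey} and \eqref{v bounds}. As $\det g=1$, this gives \eqref{strain} on $\Psi(\Omega)$.

We now fix $\lambda$ and $\rho$. We take $V$ to be the interior of $\frac12Q_0$, which is a fixed neighborhood of $x_0$ in $M$. For $N$ large, $V\setminus\Psi(\Omega)$ is covered by disks of radius $C\lambda$ centered at the points $\Psi(x_B)$. Their number is bounded by \eqref{number blocks}.
\end{proof}

\subsection{The upper bound}

\begin{corollary}\label{cor upper}
On every closed surface, $\psi(N)\le c_0N+C\sqrt N$ for $N$ large.
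\end{corollary}

\begin{proof}
Fix a triangulation of $M$ such that each open triangle $V_i$ lies in one of the neighborhoods given by Theorem \ref{thm maps}. Let $y_i$ and $Z_i$ be the corresponding maps and sets, and let $W_i=V_i\setminus Z_i$.

The image $\Sigma\subset\T$ of the boundary of the honeycomb consists of three segments of length $c_0/3$. Their unit tangents $\tau_k$ satisfy $\frac13\sum_k\tau_k\otimes\tau_k=\frac12\Id$. Since $y_i$ preserves area, Fubini's theorem and the Cauchy--Schwarz inequality give
\begin{align*}
\int_\T\HH^1\big(W_i\cap y_i^{-1}(t+\Sigma)\big)\,dt&=\frac{c_0}3\sum_{k=1}^3\int_{W_i}|(Dy_i)^{-1}\tau_k|\\
&\le c_0\int_{W_i}\sqrt{\frac{\mathrm s^2+\mathrm s^{-2}}2}\le c_0|V_i|+C\,R\,.
\end{align*}
Choose $t=t_i$ for which the length does not exceed this bound.

The hexagon $H$ is convex and has diameter less than $3/2$, and the local inverses of $y_i$ are $2$-Lipschitz. Let $x\in V_i$ be at distance more than $4$ from $Z_i\cup\pa V_i$. By lifting segments issuing from $y_i(x)$, we see that $x$ lies in the closure of a component of $W_i\setminus y_i^{-1}(t_i+\Sigma)$ which is compactly contained in $W_i$ and is mapped diffeomorphically onto an open hexagon. Such a component has unit area.

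Take all these components as chambers. The union of their boundaries has length at most $c_0N+CR$. The rest of $M_N$ has integer area and is contained in the closed $4$-neighborhood of $\bigcup_i(Z_i\cup\pa V_i)$. Its area is thus at most $CR$, and we divide it by Lemma \ref{lemma cut}.
\end{proof}

\section{Regular partitions and their excess}\label{sec reduction}

Hales' inequality fails on very small cells. In this section we erase such cells and keep track of what is changed.

Given $\ell\ge10$, a face $F$ of a network $\Gamma$ is {\it $\ell$-tame} if it is a disk with six vertices, $P(F)\le\ell$ and $1/2\le|F|\le2$. For $N$ large such a face has diameter at most $\ell$. We set $\eta_F=\eta(\pa F)$, computed in normal coordinates centered at a chosen point of $F$, so that $\eta_F\le C$. We denote by $D_\ell(\Gamma)$ the union of the closures of the faces which are not $\ell$-tame.

\begin{theorem}\label{thm reduction}
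If $N$ is large and $\E$ is a regular $N$-partition, then there is a network $\Gamma\subset\pa\E$ with the following properties.
\begin{enumerate}
\item[(i)] For every $\ell\ge10$,
\[
|I_1(D_\ell(\Gamma))|+\sum_{F\ \ell\text{-tame}}\eta_F^2\le C(\ell)\,\ex(\E)\,.
\]
\item[(ii)] Every hexagonal chamber whose closure is disjoint from $D(\E)$ is a face of $\Gamma$, with the same vertices.
\end{enumerate}
Moreover, $\sum_h\alpha(\E(h))^2\le C\,\ex(\E)$. If the chambers of $\E$ are connected, then at most $C\,\ex(\E)$ of them are not hexagonal.
\end{theorem}

\begin{proof}
{\it Step one}: We construct $\Gamma$. To {\it absorb} a face $F$ into an adjacent face $G$ means to delete all their common edges and to erase the endpoints of those edges from the list of vertices. The result is again a network. Starting from $\pa\E$, we perform the following operations for as long as possible.
\begin{enumerate}
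\item[(a)] If there is a closed edge of length at most $10$, it bounds a small disk. We absorb the adjacent face inside this disk into the adjacent face outside it.
\item[(b)] If a face has perimeter at most $10$, area less than $1/90$ and at most six edges, we absorb it into the face across its longest edge.
\end{enumerate}
Each operation reduces the number of faces, so the process ends with a network $\Gamma$.

Consider the functional $\Phi=2\,\HH^1(\text{network})-\sum_F\Theta(|F|)$. Since cells have area at most one, its initial value is $2(P(\E)-c_0N)$. Let $a$ be the area of the absorbed face. For $N$ large, the isoperimetric inequality shows that twice the deleted length is at least $7\min\{1,a\}$ in case (a), and at least $11a$ in case (b). On the other hand, for every $b>0$,
\[
\Theta(a)+\Theta(b)-\Theta(a+b)\le\big(2c_0+\tfrac12\big)\min\{1,a\}\le5\min\{1,a\}\,.
\]
Let $m$ be the sum of $\min\{1,a\}$ over all the operations. We have shown that
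\begin{equation}\label{Phi}
\Phi(\Gamma)+2m\le2\,\ex(\E)\,.
\end{equation}

\medskip
\noindent{\it Step two}: We prove (ii). A face absorbed by (b) is made of defective cells. Hence the edges deleted and the vertices erased by (b) lie in $D(\E)$. Operation (a) deletes a single closed edge and erases no vertex. That edge is either a closed edge of $\pa\E$, which lies in $D(\E)$, or a union of edges of $\pa\E$ whose endpoints were erased earlier. In all cases, every deleted edge of $\pa\E$ meets $D(\E)$, and every erased vertex belongs to $D(\E)$. This gives (ii).

\medskip
\noindent{\it Step three}: We assign a deficit to each face of $\Gamma$. Let $e$ be an edge of a face $F$, of length $\ell_e\le10$. It is not closed, by (a). Let $x_{e,F}$ be the oriented area between $e$ and the minimizing geodesic joining its endpoints, positive for a bulge out of $F$. Set $\sigma_F=\sum_e\tau(x_{e,F})$, where longer edges are omitted. Then $\sum_F\sigma_F=0$. Dido's inequality in normal coordinates gives, for $N$ large,
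\begin{equation}\label{dido}
c_0|\tau(x_{e,F})|\le c_0\sqrt{|x_{e,F}|/2}\le0.53\,\ell_e\,.
\end{equation}
For a constant $C_1$ to be chosen below, we define
\[
e_F=P(F)+a_1\big(k_F-6\chi(F)\big)+c_0\sigma_F-\Theta(|F|)+C_1\frac{P(F)}N\,.
\]
By \eqref{euler}, \eqref{Phi} and $\HH^1(\Gamma)\le P(\E)$,
\begin{equation}\label{sum deficits}
\sum_Fe_F+2m\le C\,\ex(\E)\,.
\end{equation}
We claim that
\begin{align}
e_F&\ge c\,\big(1+P(F)+|F|+b_F\big)&&\mbox{if $F$ is not $10$-tame}\,,\label{wild}\\
e_F&\ge c\,\big(\eta_F^2+\alpha(F)^2+\big||F|-1\big|\big)&&\mbox{if $F$ is $10$-tame}\,.\label{tame}
\end{align}
We distinguish four cases.

If $P(F)>10$, then \eqref{dido}, $\chi(F)\le2-b_F$ and $a_1<1/10$ give
\[
e_F\ge0.47P(F)-0.6-2c_0+6a_1(b_F-1)+\tfrac12(|F|-1)_+\,.
\]
This implies \eqref{wild}, because $0.6+2c_0<4.4$.

If $P(F)\le10$ and $|F|>N/2$, then $e_F\ge|F|/2-C+6a_1b_F$, and \eqref{wild} holds for $N$ large.

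If $P(F)\le10$ and $|F|<1/90$, then $F$ has no closed edge by (a), so $k_F\ge7$ by (b). Also $0.47P(F)\ge2c_0|F|$ by the isoperimetric inequality. Hence $e_F\ge a_1+6a_1(b_F-1)$, which gives \eqref{wild}.

Finally, let $P(F)\le10$ and $1/90\le|F|\le N/2$. Each boundary curve of $F$ bounds a small disk, and $F$ lies inside one of these disks. Thus $F$ is a small disk, bounded by a curve $\gamma$, with $b_F-1$ holes. Let $\ell'$ be the total length of the boundaries of the holes. Their total area $A'$ is at most $0.8\,\ell'$, because $10/4\pi<0.8$. Filling the holes decreases $\Theta$ by at most $A'/2\le0.4\,\ell'$. By \eqref{dido}, the boundaries of the holes contribute at least $0.47\,\ell'$ to $P(F)+c_0\sigma_F$. Passing to normal coordinates centered at a point of $F$ changes the length, the enclosed area and the sum of the bulges of $\gamma$ by at most $CP(F)/N$. For $C_1$ large we conclude that
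\[
e_F\ge\hh(\gamma)+6a_1(b_F-1)+\frac{P(F)}N\,.
\]
In these coordinates $\gamma$ has length at most $11$, encloses area at least $1/100$, and has at least two vertices. Lemma \ref{lemma planar} now gives both \eqref{wild} and \eqref{tame}.

\medskip
\noindent{\it Step four}: We conclude. Since $|I_1(F)|\le|F|+C(b_F+P(F))$, statement (i) follows from \eqref{sum deficits}, \eqref{wild} and \eqref{tame}. Here we also use that $\eta_F\le C(\ell)$ when $F$ is $\ell$-tame but not $10$-tame.

Each face $F$ of $\Gamma$ has grown from one cell $F_0$ of $\E$ by successive absorptions. For $10$-tame $F$, set
\[
\delta_F=|F\setminus F_0|+\big||F|-1\big|\,.
\]
All the faces absorbed in forming $F$ have area at most $2$. Hence $\sum\delta_F\le C\ex(\E)$, by \eqref{sum deficits} and \eqref{tame}. The other faces have total area at most $C\ex(\E)$, by \eqref{wild}. It follows that at least $N-C\ex(\E)$ faces are $10$-tame and satisfy $\delta_F<1/4$.

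For these faces $|F_0|>3/4$, so the chambers $\E(h)\supset F_0$ are distinct. They satisfy $\alpha(\E(h))\le\alpha(F)+2\delta_F$. For the remaining chambers we use $\alpha\le3$. This proves that $\sum_h\alpha(\E(h))^2\le C\ex(\E)$.

If the chambers are connected, then only operation (a) is used, and it is used $m$ times. A chamber which is not hexagonal either takes part in one of these operations or is a face of $\Gamma$ which is not $10$-tame. There are at most $C\ex(\E)$ such chambers.
\end{proof}

\section{Curvature and defects}\label{sec curvature}

\subsection{A rigidity estimate for networks}

\begin{proposition}\label{prop rigidity}
Given $\kappa>0$ and $\ell\ge10$, there are $c,\rho>0$ such that the following holds for $N$ large. Let $\Gamma$ be a network in $M_N$, let $|K(x)|\ge\kappa$ and $r\le\rho R$, and set $d=|I_1(D_\ell(\Gamma))\cap B_{x,r}|$. If
\[
T\ge d+1\qquad\mbox{and}\qquad T\ge\sum_{F\ \ell\text{-tame}}\eta_F^2\,,
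\]
then
\[
(d+1)\,T\ge c\,r^6/N^2\,.
\]
\end{proposition}

\begin{proof}
Write $D=D_\ell(\Gamma)$, and set
\[
s=\frac r8\,,\qquad\e=\frac{s^2}N\le\rho^2\,,\qquad L=\sqrt{\frac T{d+1}}\ge1\,.
\]
We must prove that $\sqrt{(d+1)T}\ge c\,\e s$. Let $c_1$ be a small constant, to be fixed below. If $L>c_1s$, there is nothing to prove, because $\sqrt{(d+1)T}\ge L$. We therefore assume that $1\le L\le c_1s$.

We use isothermal coordinates $z\in\mathbb C$ centered at $x$, in which the metric is $e^{2\varphi}|dz|^2$. After a holomorphic change of coordinates, $\varphi(0)=0$ and $\nabla\varphi(0)=0$. Recall that $\Delta\varphi=-e^{2\varphi}K/N$. For $\rho$ small, $\D_{4s}\subset B_{x,r}$, and on this disk
\begin{equation}\label{phi}
|\varphi|+s|\nabla\varphi|\le C\e\,,\qquad\mbox{$\Delta\varphi$ has constant sign}\,,\qquad s^2|\Delta\varphi|\ge\frac\kappa2\,\e\,.
\end{equation}
The constants are uniform in $x$, by compactness of $M$. Distances are now measured in the coordinate $z$.

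For each tame face $F\subset\D_{3s}$, we fix once and for all a regular hexagon $H_F$ and an orientation-preserving correspondence between the vertices of $F$ and those of $H_F$. By \eqref{phi} and the definition of $\eta_F$, we can arrange that $H_F$ has area $e^{-2\varphi(z_F)}$ for some $z_F\in F$, and that corresponding vertices are at distance at most $C(\eta_F+\e/s)$.

\medskip
\noindent{\it Step one}: We define lattice coordinates away from $D$. Let $z\in\D_{2s}$ satisfy $\dist(z,D)\ge C_3L$, where $C_3$ is a large constant. We take $c_1$ so small that $4C_3L\le s$.

Every face meeting $\D_{z,C_3L}$ is a topological hexagon, and three faces meet at each vertex. Choose for each face an orientation-preserving homeomorphism onto $H$, proportional to arclength on each edge. This disk is simply connected, so these charts continue to a developing map on it. The developing map is a local homeomorphism into the plane which sends faces to cells of the honeycomb. It is unique up to composition with
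\begin{equation}\label{symmetry}
w\mapsto\vartheta w+\xi\,,\qquad\vartheta^6=1,\ \xi\in\Lambda\,.
\end{equation}
We normalize it so that $z$ is sent into $H$.

Tame faces have bounded diameter and area at least $1/2$. A segment of length $2L$ issuing from $z$ therefore meets at most $CL$ faces. Hence $\D_{z,2L}$ is developed into $\D_{C_2L}$ for some constant $C_2$. Conversely, a radius of $\D_{C_2L+6}$ meets at most $CC_2L$ cells of the honeycomb, so it lifts to a path of diameter at most $CC_2L$. If $C_3$ is large, the developing map thus has a continuous right inverse on $\D_{C_2L+6}$, whose image contains $\D_{z,2L}$.

We obtain distinct faces $F_\xi\subset\D_{z,C_3L}$, indexed by $\xi\in\Lambda\cap\D_{C_2L+4}$. They are glued together like the cells $\xi+H$, and those with $|\xi|<C_2L+1$ cover $\D_{z,2L}$. Let $S_\xi$ be the orientation-preserving similarity which maps $\xi+H$ onto $H_{F_\xi}$ and respects the correspondence of the vertices. We define
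\[
y=S_\xi^{-1}\quad\mbox{on $F_\xi$}\,,\qquad\tilde y=y*\varrho_L\quad\mbox{near $z$}\,,
\]
where $\varrho_L=L^{-2}\varrho(\cdot/L)$ and $\varrho$ is a smooth probability density supported in $\D_1$. Locally, $\tilde y$ is determined up to \eqref{symmetry}. Set $p=\pa\tilde y$ and $q=\bar\pa\tilde y$, where $\pa$ and $\bar\pa$ are the complex derivatives. The functions $p^6$ and $p^5q$ are then single-valued and smooth on $\D_{2s}\cap\{\dist(\cdot,D)>C_3L\}$.

\medskip
\noindent{\it Step two}: For $z$ as above, we prove that
\begin{equation}\label{pointwise}
\big||p(z)|-e^{\varphi(z)}\big|+|q(z)|+L\,|\nabla p(z)|\le C\,\beta(z)\,,
\end{equation}
where
\[
\beta(z)^2=\frac1{L^2}\sum_{F\subset\D_{z,C_3L}}\eta_F^2+\Big(\frac{L\e}s\Big)^2\le C\,.
\]
Divide each $\xi+H$ into six triangles at its center. Let $u$ be the continuous piecewise affine map which sends $\xi$ to $S_\xi(\xi)$, and the vertices of $\xi+H$ to the corresponding vertices of $F_\xi$. Then
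\begin{equation}\label{u and S}
\|u-S_\xi\|_{W^{1,\infty}(\xi+H)}\le C\big(\eta_{F_\xi}+\e/s\big)\,.
\end{equation}
By \eqref{phi}, $DS_\xi$ is within $CL\e/s$ of $e^{-\varphi(z)}SO(2)$. Apply Theorem \ref{thm FJM} and the Poincar\'e inequality on $\D_{C_2L+2}$. We find an orientation-preserving similarity $S$, of ratio $e^{-\varphi(z)}$, such that
\begin{equation}\label{u and global S}
\int_{\D_{C_2L+2}}|u-S|^2\le C\,L^4\beta(z)^2\,.
\end{equation}

For $w\in F_\xi$, the point $y(w)$ is at bounded distance from $\xi$. Since $S-S_\xi$ is affine,
\[
|y(w)-S^{-1}(w)|\le C\,|S(y(w))-S_\xi(y(w))|\le C\,\|S-S_\xi\|_{L^2(\xi+H)}\,.
\]
Together with \eqref{u and S} and \eqref{u and global S}, this gives
\[
\int_{\D_{z,2L}}|y-S^{-1}|^2\le CL^4\beta(z)^2\,.
\]
Differentiating the convolution, we obtain $|D\tilde y-DS^{-1}|+L|D^2\tilde y|\le C\beta(z)$ at $z$. This proves \eqref{pointwise}, because $S^{-1}$ is complex affine with ratio $e^{\varphi(z)}$.

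Each face contributes to $\beta^2$ on a set of area at most $CL^2$. Hence, integrating over the set where $\beta$ is defined,
\begin{equation}\label{beta}
\int\beta^2\le C\,(T+L^2\e^2)\,.
\end{equation}

\medskip
\noindent{\it Step three}: We show that $p^6$ is close to a holomorphic function. Since $\bar\pa p=\pa q$,
\begin{equation}\label{identity}
\bar\pa(p^6)=6\,\pa(p^5q)-30\,p^4q\,\pa p\,.
\end{equation}
Let $\zeta$ be a $(C/L)$-Lipschitz cut-off function which vanishes where $\dist(\cdot,D)\le2C_3L$ and equals one where $\dist(\cdot,D)\ge3C_3L$. A maximal $L$-separated subset of $D\cap\D_{3s}$ has at most $Cd$ points. Therefore
\[
|\{\zeta<1\}\cap\D_{2s}|\le C\,L^2d\,.
\]
Set $W=\zeta p^6$ and $G=6\zeta p^5q$. By \eqref{identity}, we have $\bar\pa W=\pa G+\mu$ in $\D_{2s}$, where
\[
\mu=p^6\,\bar\pa\zeta-6p^5q\,\pa\zeta-30\,\zeta\,p^4q\,\pa p\,.
\]
By \eqref{pointwise} and \eqref{beta}, with norms taken on $\D_{2s}$,
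\[
\frac{\|\mu\|_{L^1}}s+\frac{\|G\|_{L^2}}s+\frac{\||W|-e^{6\varphi}\|_{L^1}}{s^2}\le C\,\delta\,,\qquad\delta:=\frac1s\Big(Ld+\frac TL+\sqrt T+L\e\Big)\,.
\]
We now rescale $\D_{2s}$ to $\D_2$, keeping the same names for the functions. Then $\bar\pa W=\pa G+\mu$, with $\|\mu\|_{L^1(\D_2)}+\|G\|_{L^2(\D_2)}\le C\delta$. Subtract from $W$ the Cauchy transform of $\mu1_{\D_2}$ and the Beurling transform of $G1_{\D_2}$. Both have $L^1(\D_2)$-norm at most $C\delta$. What remains is a holomorphic function $h$ on $\D_2$ with
\begin{equation}\label{holomorphic}
\big\||h|-e^{6\varphi}\big\|_{L^1(\D_2)}\le C\,\delta\,.
\end{equation}

\medskip
\noindent{\it Step four}: We prove that $\delta\ge c_2\e$, with $c_2>0$ independent of $c_1$. We may assume $\delta\le\e$. Then $\||h|-1\|_{L^1(\D_2)}\le C\rho^2$, by \eqref{phi} and \eqref{holomorphic}. If $\rho$ is small enough, a normal families argument gives $1/2\le|h|\le2$ on $\D_1$. Hence $\log|h|$ is harmonic on $\D_1$, and
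\[
\|\log|h|-6\varphi\|_{L^1(\D_1)}\le C\delta\,.
\]
Fix a non-negative $\theta\in C^\infty_c(\D_1)$ which is not identically zero. By the rescaled form of \eqref{phi},
\[
c\,\e\le\Big|\int6\,\theta\,\Delta\varphi\Big|=\Big|\int\big(6\varphi-\log|h|\big)\,\Delta\theta\Big|\le C\,\delta\,,
\]
as claimed.

Finally, by our choice of $L$, each of $Ld$, $T/L$ and $\sqrt T$ is at most $\sqrt{(d+1)T}$. Therefore
\[
c_2\,\e s\le3\sqrt{(d+1)T}+c_1\,\e s\,,
\]
and it suffices to take $c_1\le c_2/2$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm energy}]
The upper bound is Corollary \ref{cor upper}. Let $\E$ be an isoperimetric partition, and let $\Gamma$ be given by Theorem \ref{thm reduction}. Apply Proposition \ref{prop rigidity} at a maximum point of $|K|$, with $\ell=10$ and $r=\rho R$. By Theorem \ref{thm reduction}(i) we can take $T=C\ex(\E)$. As $d+1\le T$, we obtain $\ex(\E)^2\ge cN$. For $N$ large this means that $P(\E)-c_0N\ge c\sqrt N$.
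\end{proof}

\begin{proof}[Proof of Theorem \ref{thm product}]
Since $\ex(\E)\ge1$, we may assume $r\ge4\ell$. Let $\Gamma$ be given by Theorem \ref{thm reduction}. By statement (ii) of that theorem, every cell contained in a face which is not $\ell$-tame is either defective or a hexagonal chamber whose closure meets $D(\E)$. Every point of $D_\ell(\Gamma)$ is thus within distance $\ell$ of $D(\E)$. A covering argument gives
\[
|I_1(D_\ell(\Gamma))\cap B_{x,r/2}|\le C\,|I_1(D(\E))\cap B_{x,r}|\,.
\]
We conclude by applying Proposition \ref{prop rigidity} in $B_{x,r/2}$ with $T=C\ex(\E)$.
\end{proof}

The next lemma relates the size of the defect set to the number of defective cells.

\begin{lemma}\label{lemma count}
If a regular partition $\E$ has $k$ defective cells and all its edges have length at most $\ell$, then $|I_1(D(\E))|\le C(\ell)\,(k+1)$.
\end{lemma}

\begin{proof}
Hexagonal chambers contribute nothing to \eqref{euler}. Summing over the defective cells, we get
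\[
\sum_F\big(k_F+6(1-\chi(F))\big)=6k-6\chi(M)\,.
\]
Each cell satisfies $\chi(F)\le1$, and has at most $k_F+b_F\le k_F+(1-\chi(F))+1$ edges. The defective cells therefore have at most $7k+C$ edges in total. Their total area is at most $k$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm defects}]
By Corollary \ref{cor upper}, $\ex(\E)\le C\sqrt N$. By Lemma \ref{lemma cut}, all the edges of $\E$ have length at most $C$. In particular, the hexagonal chambers have perimeter at most some $\ell=\ell(M)$. Theorem \ref{thm product} then gives (ii). Taking $r=\rho\sqrt N$ in (ii) and using Lemma \ref{lemma count}, we obtain (i). Statement (iii) is the last part of Theorem \ref{thm reduction}.
\end{proof}

\section{Some applications of the main theorems}\label{sec appl}

\begin{proof}[Proof of Corollary \ref{cor fullerene}]
The first assertion follows from Theorem \ref{thm defects}(i). For the second, Theorem \ref{thm product} with $r=\rho\sqrt N$ and Lemma \ref{lemma count} give $\ex(\E)\ge cN/(k+1)$. Since $k\le\sqrt N$, the right-hand side is larger than $2$ for $N$ large. Hence $P(\E)-c_0N\ge\ex(\E)/2$.
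\end{proof}

\begin{proof}[Proof of Corollary \ref{cor dense}]
Apply Theorem \ref{thm defects}(ii) with $\kappa=\min|K|$ and $r=(2/c)^{1/6}N^{5/12}$. This radius is admissible for $N$ large. We find that $I_1(D(\E))$ meets $B_{x,r}$ for every $x$. On $M$, every point is therefore within distance $CN^{-1/12}$ of the defect set.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lemma jacobian}}\label{sec appendix}

Let $\mathcal R=D^2\Delta^{-1}$ be the matrix of second-order Riesz transforms. It is bounded on $L^2(\R^2)$, and its kernel is $O(|z|^{-2})$. We first check the classical estimate
\begin{equation}\label{riesz}
\|\mathcal Rh\|_*\le C\|h\|_*\,,\qquad h\in L^2(\R^2)\,.
\end{equation}
Given $z$ and $t\ge1$, write $h=h_1+h_2$ with $h_1=h\,1_{\D_{z,2t}}$. Then $\|\mathcal Rh_1\|_{L^2}\le Ct^{1/2}\|h\|_*$. On $\D_{z,t}$,
\[
|\mathcal Rh_2|\le C\sum_{k\ge1}(2^kt)^{-2}\int_{\D_{z,2^{k+1}t}}|h|\le C\,t^{-1/2}\|h\|_*\,.
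\]
Hence $\|\mathcal Rh\|_{L^2(\D_{z,t})}\le Ct^{1/2}\|h\|_*$. Since $\Delta(\mathcal Rh)=D^2h$, the interior Schauder estimates give
\[
\|\mathcal Rh\|_{C^{0,1/2}(\D_{z,1})}\le C\big(\|h\|_{C^{0,1/2}(\D_{z,2})}+\|\mathcal Rh\|_{L^2(\D_{z,2})}\big)\,,
\]
and \eqref{riesz} follows.

Now set $h_0=0$ and $h_{k+1}=f-\det(\mathcal Rh_k)$. The norm $\|\cdot\|_*$ is submultiplicative up to a constant, and it controls the supremum norm. If $\delta_0$ is small, induction and \eqref{riesz} give
\[
\|h_k\|_*\le2\|f\|_*\,,\qquad\|h_{k+1}-h_k\|_{L^2}\le\tfrac12\|h_k-h_{k-1}\|_{L^2}\,.
\]
Thus $h_k$ converges in $L^2$ to a solution of $h+\det(\mathcal Rh)=f$ with $\|h\|_*\le2\|f\|_*$. The field $\mathcal Rh$ is continuous and curl-free, so it equals $Dv$ for some $v\in C^1(\R^2;\R^2)$. Since its trace is $h$,
\[
\det(\Id+Dv)=1+h+\det(\mathcal Rh)=1+f\,.
\]
The bound on $Dv$ follows from \eqref{riesz}.\qed

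\end{document}
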